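\documentclass[reqno,12pt]{amsart}
\usepackage[hmargin=27mm,top=24mm,bottom=24mm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Recurrence of the multiplicative random walk in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

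\begin{abstract}
We prove that the partial sums of a random multiplicative function with $f(p)$ uniform on $\{\pm1,\pm i\}$ almost surely visit every Gaussian integer infinitely often. This answers a question of Aymone, Heap and Zhao. Moreover, the number of visits to a given point up to time $X$, divided by $\log X\sqrt{\log\log X}$, converges in probability to a constant times the reciprocal of the total mass of a critical multiplicative chaos.
\end{abstract}
\maketitle

\section{Introduction}

The partial sums of the M\"obius function are often likened to a random walk. In one respect the likeness is a theorem: they take both signs infinitely often and move by steps of size at most one, so they return to $0$ infinitely often. For a multiplicative function with complex values this reasoning is not available, because a walk in the plane can oscillate around a point for ever without touching it.

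We study this problem for random multiplicative functions. Fix an integer $k\geq2$ and put $\omega=e^{2\pi i/k}$. Let the $f(p)$, for $p$ prime, be independent and uniform on the powers of $\omega$, and set
\[
f(n)=\mu^2(n)\prod_{p\mid n}f(p),\qquad \M(x)=\sum_{n\leq x}f(n).
\]
Then $\M$ is a walk on $\ZZ[\omega]$ which takes a step at each squarefree integer. The case $k=2$ is Wintner's Rademacher model \cite{Wi}. For this model, and for the Steinhaus model in which $f(p)$ is uniform on the unit circle, the size of the partial sums is now well understood. Harper \cite{H1} showed that it is typically $\sqrt x/(\log\log x)^{1/4}$, and traced the extra cancellation to critical multiplicative chaos. Gorodetsky and Wong \cite{GW} found the limiting distribution in the Steinhaus case. The largest fluctuations are almost surely $\sqrt x(\log\log x)^{1/4+o(1)}$, by the lower bound of Harper \cite{H2} and the upper bounds of Durkan and Pearce-Crump \cite{DP} and of Verreault \cite{Ve}.

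Much less is known about visits to a prescribed point. For $k=2$, Aymone, Heap and Zhao \cite{AHZ} proved that $\M$ almost surely visits every integer infinitely often, by producing sign changes. After work of Geis and Hiary \cite{GH} and of Klurman, Lamzouri and Munsch \cite{KLM}, Gou and Xu \cite{GX} showed that there are almost surely $\gg\log\log x$ sign changes up to $x$; see \cite{Ay} for a bound on average. In \cite[Section 3]{AHZ} it is asked whether the walk on $\ZZ^2$ given by $k=4$ returns to the origin infinitely often. We show that it does.

\begin{theorem}\label{thm:rec}
Let $k=4$. Almost surely, for every $z\in\ZZ[i]$ there are infinitely many integers $n$ with $\M(n)=z$.
\end{theorem}

In fact we obtain an asymptotic formula for the number of visits
\[
N_z(X)=\#\{n\leq X:\ n\text{ squarefree},\ \M(n)=z\}
\]
in all three cases in which $\ZZ[\omega]$ is a lattice in the plane. Let $\Delta$ be the area of a fundamental domain, so that $\Delta=1$ for $k=4$ and $\Delta=\sqrt3/2$ for $k=3,6$.

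\begin{theorem}\label{thm:main}
Let $k\in\{3,4,6\}$. The limit in probability
\[
V=\lim_{X\to\infty}\frac{\sqrt{\log\log X}}{\log X}\int_1^X\frac{|\M(t)|^2}{t^2}\,dt
\]
exists, and $0<V<\infty$ almost surely. For every $z\in\ZZ[\omega]$,
\[
\frac{N_z(X)}{\log X\sqrt{\log\log X}}\longrightarrow\frac{6\Delta}{\pi^3V}
\]
in probability as $X\to\infty$.
\end{theorem}

The variable $V$ is the total mass of a critical chaos measure attached to the Euler product of $f$, and it is not constant (Remark \ref{rem:V}). Its existence is deduced from \cite{GW}; the new assertion is the one about $N_z(X)$. The following consequences are immediate and do not mention $V$.

\begin{corollary}\label{cor}
Let $k\in\{3,4,6\}$ and $z\in\ZZ[\omega]$. Then, in probability,
\[
\frac{N_z(X)}{(\log X)^2}\int_1^X\frac{|\M(t)|^2}{t^2}\,dt\longrightarrow\frac{6\Delta}{\pi^3}.
\]
For each fixed $\epsilon>0$, the probability that $\M$ visits $z$ during $(X,X^{1+\epsilon}]$ tends to $1$.
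\end{corollary}

The simple random walk on $\ZZ^2$ behaves quite differently. By a theorem of Erd\H os and Taylor \cite{ET}, its number of returns up to time $X$, divided by $\pi^{-1}\log X$, converges in law to an exponential variable. It does not converge in probability, and the chance of a return during $(X,X^{1+\epsilon}]$ tends to $\epsilon/(1+\epsilon)$. Informally, the reason for the difference is this. Both walks return in bursts of about $\log X$ visits. For the simple walk a bounded number of bursts account for most of the visits. Harper's extra cancellation raises the number of bursts to about $\sqrt{\log\log X}$, and a law of large numbers takes over.

The proof is a second moment argument, conditional on the primes up to $y$, for times between $y^{1.05}$ and $y^{1.1}$. Conditioning of this kind, and the passage from the conditional variance to an Euler product, are due to Harper \cite{H1,H2}. The main difficulty is to bound the chance of visits at two times $x<x'$. Every gap $x'-x$ matters, from $1$ up to a power of $y$, and the pairs with $x'\leq 3x/2$ may be neglected only by a margin of about $\sqrt{\log\log y}$. For short gaps we count squarefree integers with a large prime factor. For medium gaps we combine a deterministic estimate with a fourth moment. For long gaps we must rule out that $e^{-u/2}\M(e^u)$ has many approximate periods, and we do this by a subadditivity argument together with a growth estimate for its mean square (Lemma \ref{lem:growth}).

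Theorem \ref{thm:main} also completes a multiplicative analogue of P\'olya's theorem, which we record in Section \ref{sec:polya}: the walk is recurrent exactly when $\ZZ[\omega]$ has rank at most two.

\section{Proof of the main result}

Since $N_z(X)$ is non-decreasing and $\ZZ[i]$ is countable, Theorem \ref{thm:rec} follows from Theorem \ref{thm:main}. Throughout this section $k\in\{3,4,6\}$ and $z\in\ZZ[\omega]$ are fixed, $y$ is a large parameter, and
\[
L=\log y,\qquad \lambda=\sqrt{\log L},\qquad J=[1.05,\,1.1].
\]
Unless we say otherwise, limits of random quantities are limits in probability as $y\to\infty$. We use freely that such convergence is equivalent to almost sure convergence along a subsequence of any given sequence, and that one subsequence can serve for countably many limits. In particular, weak convergence of random measures may be tested against random bounded continuous functions.

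Let $\F_y$ be the $\sigma$-algebra generated by $(f(p))_{p\leq y}$, and let $\PP_y$ and $\EE_y$ denote conditioning on it. Let $P(n)$ be the largest prime factor of $n$, and put
\[
\M_y(x)=\sum_{\substack{n\leq x\\ P(n)\leq y}}f(n),\qquad g(u)=e^{-u/2}\M(e^u),\qquad g_y(u)=e^{-u/2}\M_y(e^u).
\]
The functions $g$ and $g_y$ vanish for $u<0$ and agree for $u\leq L$. We write $\|\cdot\|$ for the norm of $L^2(\RR)$ and $\|\cdot\|_\tau$ for that of $L^2(0,\tau)$, and we set
\[
I(\tau)=\|g\|_\tau^2=\int_1^{e^\tau}\frac{|\M(t)|^2}{t^2}\,dt,\qquad (S_\tau g)(u)=g(u-\tau).
\]
For $w\leq w'$, multiplicativity gives
\begin{equation}\label{eq:conv}
g_{w'}=\sum_{p\mid m\,\Rightarrow\, w<p\leq w'}\frac{f(m)}{\sqrt m}\,S_{\log m}\,g_w .
\end{equation}
For $\Re s>0$, Plancherel's theorem can be applied to the identity
\begin{equation}\label{eq:mellin}
\int_0^\infty g_y(u)e^{-(s-1/2)u}\,du=\frac{F_y(s)}{s},\qquad F_y(s)=\prod_{p\leq y}\Big(1+\frac{f(p)}{p^s}\Big).
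\end{equation}

Since $k\geq 3$, we have $\EE f(p)=\EE f(p)^2=0$. Hence the variables $f(\ell)\overline{f(\ell')}$, indexed by coprime squarefree pairs $(\ell,\ell')$, are orthonormal. It follows that for $u\geq0$ and $|u-u'|\leq1$,
\begin{equation}\label{eq:moments}
\EE|g_y(u)|^2\leq1,\quad \EE|g_y(u)|^4\ll1+u,\quad \EE|g_y(u)-g_y(u')|^2\ll|u-u'|+e^{-u}.
\end{equation}
For $\xi\in\CC$ we write $\ee(\xi)=\exp(i\Re\xi)$, and we note that
\begin{equation}\label{eq:Phi}
\Phi(\xi):=\EE\,\ee(\xi f(p))=e^{-|\xi|^2/4}+O(|\xi|^3).
\end{equation}

Finally, $\rho$ is the Dickman function and $\hat\rho(\beta)=\int_0^\infty\rho(v)e^{-\beta v}dv$. Recall \cite[Chapter III.5]{Te} that $\rho=1$ on $[0,1]$, that $v\rho'(v)=-\rho(v-1)$ for $v>1$, that $\hat\rho(0)=e^\gamma$, and that $\prod_{p\leq y}(1-p^{-1-\beta/L})^{-1}\sim\hat\rho(\beta)L$ for fixed $\beta\geq0$.

\subsection{Some results for random Euler products}

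We quote two probabilistic results. Let the $\alpha(p)$ be independent and uniform on the unit circle, let $A_y(s)=\prod_{p\leq y}(1-\alpha(p)p^{-s})^{-1}$, and put
\[
m_{y,\beta}(dt)=\lambda\frac{|A_y(s)|^2}{\EE|A_y(s)|^2}\,dt,\qquad s=\frac12+\frac{\beta}{2L}+it .
\]
Gorodetsky and Wong \cite[Theorem 1.1, Corollary 1.2 and Theorem 1.3]{GW} proved that there is a random Radon measure $m_\infty$ on $\RR$, almost surely non-zero and non-atomic, such that for each fixed $\beta\geq0$,
\begin{equation}\label{eq:GW}
\int\psi\,dm_{y,\beta}\longrightarrow\int\psi\,dm_\infty
\end{equation}
with a finite limit, whenever $\psi$ is continuous and $\psi(t)\ll(1+|t|)^{-b}$ for some $b>1$. The second result is the strong invariance principle \cite{Ei,Za}: a sequence of bounded, centred, i.i.d.\ vectors in $\RR^2$ can be coupled with a sequence of centred i.i.d.\ Gaussian vectors of the same covariance so that, almost surely, the $n$th partial sums differ by $O(n^{1/3})$.

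We transfer \eqref{eq:GW} to $f$ by coupling. Comparisons of Euler products by coupling go back to Saksman and Webb \cite{SW}; see also \cite{HKK}.

\begin{lemma}\label{lem:chaos}
For $\beta\geq0$ let
\[
\nu_{y,\beta}(dt)=\frac{\lambda}{2\pi L}\Big|\frac{F_y(s)}{s}\Big|^2dt,\qquad s=\frac12+\frac{\beta}{2L}+it .
\]
There is a random measure $\nu$ on $\RR$, almost surely finite, non-zero and non-atomic, such that $\nu_{y,\beta}\to\hat\rho(\beta)\nu$ weakly, for each fixed $\beta\geq0$.
\end{lemma}

\begin{proof}
As vectors in $\RR^2$, $f(p)$ and $\alpha(p)$ have the same covariance. Coupling both sequences with one Gaussian sequence, we may assume that $\sum_{p\leq x}(f(p)-\alpha(p))\ll x^{1/3}$ almost surely. The sums $\sum_{p\leq x}f(p)^2$ and $\sum_{p\leq x}\alpha(p)^2$ have centred i.i.d.\ bounded terms, so they are almost surely $O(x^{2/3})$. Let $G_y=F_y/A_y$. For $s=\sigma+it$ with $1/2\leq\sigma\leq1$,
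\[
\log G_y(s)=\sum_{p\leq y}\Big(\frac{f(p)-\alpha(p)}{p^s}-\frac{f(p)^2+\alpha(p)^2}{2p^{2s}}+O(p^{-3/2})\Big).
\]
By partial summation, the primes $p>w$ almost surely contribute $O((1+|t|)w^{-1/6})$. So $G_y$ almost surely converges, locally uniformly in this closed strip, to a continuous function $G$ without zeros.

Now let $|t|\leq T$. The primes $p>T^6$ contribute $O(1)$, and the terms in $p^{-2s}$ with $p\leq T^6$ contribute $O(\log\log T)$. By Hoeffding's inequality, for given $w\leq T^6$ and $s$,
\[
\PP\Big(\Big|\sum_{p\leq w}\frac{f(p)}{p^s}\Big|>(\log T)^{2/3}\Big)\ll\exp\Big(-\frac{c(\log T)^{4/3}}{\log\log T}\Big),
\]
and the same holds for $\alpha$. Sum this over integers $w\leq T^6$, over a $T^{-4}$-net of points $s$, and over $T=2^j$. The Borel--Cantelli lemma then gives $\log G_y(s)\ll(\log(2+|t|))^{2/3}$ almost surely, uniformly in $y$ and $s$. In particular $|G_y(s)/s|^2\ll(1+|t|)^{-3/2}$, with a random constant.

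We have $2\pi\nu_{y,\beta}(dt)=(\hat\rho(\beta)+o(1))|G_y(s)/s|^2m_{y,\beta}(dt)$. By \eqref{eq:GW} we may pass to a subsequence along which, almost surely, $m_{y,\beta}\to m_\infty$ vaguely and $\int(1+|t|)^{-5/4}dm_{y,\beta}$ stays bounded. The lemma follows with
\[
\nu(dt)=\frac1{2\pi}\Big|\frac{G(1/2+it)}{1/2+it}\Big|^2m_\infty(dt).
\]
As a limit in probability of functions of $f$, the measure $\nu$ is a function of $f$ alone.
\end{proof}

From now on $V=\nu(\RR)$. For $\tau>0$ define
\[
\Theta(\tau)=\min\big\{\|\xi g-\xi'S_\tau g\|_{L/40}:\ \xi,\xi'\in\CC,\ \max(|\xi|,|\xi'|)=1\big\}.
\]

\begin{lemma}\label{lem:conseq}
{\rm(a)} The measures $\lambda|g_y(Lv)|^2dv$ on $[0,\infty)$ converge weakly to $V\rho(v)\,dv$. In particular $\lambda I(L)/L\to V$ and $\lambda\|g_y\|^2/L\to e^\gamma V$.

{\rm(b)} The quantity $(\lambda/L)\min_{1\leq\tau\leq2}\Theta(\tau)^2$ has an almost surely positive limit.

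{\rm(c)} For fixed $0<r_1<r_2$,
\[
\iint_{\RR^2}\Big|\lambda\int_{r_1}^{r_2}g_y(L(v-r))\,\overline{g_y(L(v'-r))}\,\frac{dr}r\Big|^2dv\,dv'\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Work along a subsequence on which Lemma \ref{lem:chaos} holds almost surely for all rational $\beta\geq0$. Let $(\xi_y,\xi'_y,\tau_y)\to(\xi,\xi',\tau)$ with $\tau_y\geq0$. By \eqref{eq:mellin}, the Laplace transform at $\beta$ of the measure $\lambda|(\xi_yg_y-\xi_y'S_{\tau_y}g_y)(Lv)|^2dv$ is
\[
\int\big|\xi_y-\xi_y'e^{-\tau_y(\beta/(2L)+it)}\big|^2d\nu_{y,\beta}\longrightarrow\hat\rho(\beta)\,W,\qquad W=\int|\xi-\xi'e^{-i\tau t}|^2d\nu .
\]
By the continuity theorem for Laplace transforms, this measure converges weakly to $W\rho(v)\,dv$. The choice $\xi=1$, $\xi'=0$ gives (a). It also follows that $(\lambda/L)\|\xi g-\xi'S_\tau g\|_{L/40}^2\to W/40$ uniformly on the compact set where $\max(|\xi|,|\xi'|)=1$ and $1\leq\tau\leq2$. On this set $W$ is continuous, and it is positive because $\nu$ gives no mass to countable sets. This proves (b).

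Expanding the square and using \eqref{eq:mellin}, we find that the integral in (c) equals
\[
\int_{r_1}^{r_2}\!\!\int_{r_1}^{r_2}\Big|\int e^{iL(r-r')t}d\nu_{y,0}(t)\Big|^2\frac{dr\,dr'}{rr'}\ll\iint\min\Big(1,\frac1{L|t-t'|}\Big)d\nu_{y,0}(t)\,d\nu_{y,0}(t').
\]
This tends to $0$, since $\nu\otimes\nu$ gives no mass to the diagonal.
\end{proof}

\begin{remark}\label{rem:V}
Part (a) is the first assertion of Theorem \ref{thm:main}. To see that $V$ is not constant, let $p<p'$ be consecutive primes, and divide $\nu$ by the factors $|1+f(p)p^{-1/2-it}|^2$ and $|1+f(p')p'^{\,-1/2-it}|^2$. The resulting measure $\nu'$ depends only on the other primes. The average of $V\overline{f(p)}f(p')$ over $f(p)$ and $f(p')$ is $(pp')^{-1/2}\int(p'/p)^{it}d\nu'$. If $V$ were constant, the last integral would vanish almost surely for all $p$. But it tends to $V$ as $p\to\infty$.
\end{remark}

\subsection{Some results for the partial sums on a logarithmic scale}

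Lemma \ref{lem:conseq} controls $I(\tau)$ at one scale at a time. We need a lower bound at all scales at once, and we get it from the next lemma, whose proof uses no chaos theory.

\begin{lemma}\label{lem:growth}
Uniformly for $1\leq\tau\leq\tau'$ and $K\geq1$,
\[
\PP\Big(I(\tau')>K\frac{\tau'}{\tau}I(\tau)\Big)\ll K^{-1/40}.
\]
\end{lemma}

\begin{proof}
We may assume that $A=K^{1/5}$ is large. We always have $I(\tau)\geq I(\log2)=1/2$ and $\EE I(\tau')\leq\tau'$. So if $\tau<A$, the probability is at most $2A/K$. Suppose that $\tau\geq A$, and put $w=e^{\tau/A}$. We show that each of the inequalities
\begin{equation}\label{eq:three}
I(\tau')\leq A^2\frac{\tau'}\tau\|g_w\|^2,\qquad \|g_w\|^2\leq2\|g_w\|_\tau^2,\qquad \|g_w\|_\tau^2\ll A^2I(\tau)
\end{equation}
fails with probability $O(A^{-1/8})$. Together they give the lemma.

By \eqref{eq:conv} and orthogonality,
\[
\EE_wI(\tau')\leq\|g_w\|^2\prod_{w<p\leq e^{\tau'}}\Big(1+\frac1p\Big)\ll A\frac{\tau'}{\tau}\|g_w\|^2 ,
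\]
so Markov's inequality deals with the first.

For the second, let $R=\|g_w\|^{-2}\int_0^\infty u|g_w(u)|^2du$. The inequality holds if $R\leq\tau/2$, so it suffices to prove that $\EE R\ll\log w$. Let $\varpi$ be the probability measure proportional to $|F_w(s)/s|^2dt$ on the line $s=1/2+it$. Differentiating Plancherel's identity for \eqref{eq:mellin} with respect to $\Re s$ gives
\[
R=\int\Re\frac1s\,d\varpi+\sum_{p\leq w}\log p\int\Re\frac{f(p)p^{-s}}{1+f(p)p^{-s}}\,d\varpi .
\]
Define $\varpi_p$ like $\varpi$, but with the Euler factor at $p$ omitted, and let $b_p=\int\Re(f(p)p^{-s})\,d\varpi_p$. Then $\EE b_p=0$, and the integral attached to $p$ equals
\[
\frac{b_p+1/p}{1+2b_p+1/p}=\frac12-\frac{1-1/p}{2(1+2b_p+1/p)}.
\]
This is concave in $b_p$, so by Jensen's inequality its mean is at most $1/(p+1)$. Thus $\EE R\leq2+\sum_{p\leq w}(\log p)/(p+1)\ll\log w$.

For the third, add the primes $w<p\leq e^\tau$ one at a time. By \eqref{eq:conv}, $g_p=g_{p-1}+f(p)p^{-1/2}S_{\log p}\,g_{p-1}$. Taking the inner product with $g_{p-1}$ in $L^2(0,\tau)$ gives
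\[
\|g_p\|_\tau\geq|1+\zeta_p|\,\|g_{p-1}\|_\tau,\qquad \zeta_p=\frac{f(p)}{\sqrt p}\cdot\frac{\langle S_{\log p}\,g_{p-1},g_{p-1}\rangle_\tau}{\|g_{p-1}\|_\tau^2}.
\]
The last quotient is $\F_{p-1}$-measurable and has modulus at most $1$. Hence
\[
\log\frac{\|g\|_\tau}{\|g_w\|_\tau}\geq\sum_{w<p\leq e^\tau}\Re\big(\zeta_p-\tfrac12\zeta_p^2\big)-O(1),
\]
and the summands are martingale differences bounded by $2p^{-1/2}$. As $\sum_{w<p\leq e^\tau}1/p=\log A+O(1)$, Azuma's inequality shows that the sum is below $-\log A$ with probability $O(A^{-1/8})$.
\end{proof}

For $0<\kappa<1$, let $\G=\G(y,\kappa)\in\F_y$ be the event that
\begin{equation}\label{eq:good}
\begin{gathered}
I(\tau)\geq\kappa\Big(\frac\tau L\Big)^{3/2}\frac L\lambda\quad\text{for all }\tau\in[1/3,L],\\
I(L)\leq\frac{L}{\kappa\lambda},\qquad \min_{1\leq\tau\leq2}\Theta(\tau)^2\geq\kappa\frac L\lambda .
\end{gathered}
\end{equation}
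Then
\begin{equation}\label{eq:goodprob}
\lim_{\kappa\to0}\,\liminf_{y\to\infty}\PP(\G)=1 .
\end{equation}
Indeed, apply Lemma \ref{lem:growth} with $\tau'=L$, $\tau=2^{-j}L\geq1$ and $K=2^{j/2}B$, and sum over $j$. Since $I$ is monotone, we get $I(\tau)\gg B^{-1}(\tau/L)^{3/2}I(L)$ for all $\tau\in[2,L]$, outside an event of probability $O(B^{-1/40})$. For $\tau\in[1/3,2]$ we have $I(\tau)\gg1$. Now use Lemma \ref{lem:conseq}(a) and (b).

After conditioning on $\F_y$, the mean of $\M(x)$ will be $\M_y(x)$. The next lemma shows that, for a single typical $f$, these means have a Gaussian distribution as $x$ varies. Discarding the integers with two prime factors in one block is a device of \cite{NPS,GW}.

\begin{lemma}\label{lem:equi}
The image of Lebesgue measure on $J$ under $v\mapsto(v,\sqrt\lambda\,g_y(Lv))$ converges weakly to the measure on $J\times\CC$ with density
\[
(v,\zeta)\longmapsto\frac{1}{\pi V\rho(v)}\exp\Big(-\frac{|\zeta|^2}{V\rho(v)}\Big).
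\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:conseq}(a) gives tightness. So it is enough to show that, for each continuous $\psi$ on $J$ and each $\xi\in\CC$,
\begin{equation}\label{eq:charf}
\int_J\psi(v)\,\ee\big(\xi\sqrt\lambda\,g_y(Lv)\big)\,dv\longrightarrow\int_J\psi(v)\,e^{-|\xi|^2V\rho(v)/4}\,dv .
\end{equation}
Fix a large integer $n$ and let $y_j=y^{j/n}$. For $1\leq j<n$, use \eqref{eq:conv} to write
\[
g_{y_{j+1}}=g_{y_j}+T_j+R_j,\qquad T_j=\sum_{y_j<p\leq y_{j+1}}\frac{f(p)}{\sqrt p}S_{\log p}\,g_{y_j},
\]
where $R_j$ comes from the composite $m$. Then $\EE_{y_j}R_j=0$, and $\EE_{y_j}\|R_j\|^2\ll j^{-2}\|g_{y_j}\|^2$ for large $y$. Let $\mathcal A_j$ be the event that $\lambda\|g_{y_j}\|^2/L\leq2Bj/n$. By Lemma \ref{lem:conseq}(a), all the $\mathcal A_j$ hold outside an event of probability at most $\PP(V>B)+o(1)$. By orthogonality,
\[
\frac\lambda L\,\EE\Big\|\one_{\mathcal A_1}g_{y_1}+\sum_{j<n}\one_{\mathcal A_j}R_j\Big\|^2\ll\frac{B\log n}{n}.
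\]
We may therefore replace $g_y$ by $\sum_jT_j$ in \eqref{eq:charf}. The error tends to $0$ in probability when first $y\to\infty$ and then $n\to\infty$.

For $v,v'\in J$, the covariance of $\sqrt\lambda\,T_j(Lv)$ and $\sqrt\lambda\,T_j(Lv')$ given $\F_{y_j}$ is
\[
C_j(v,v')=\lambda\sum_{y_j<p\leq y_{j+1}}\frac1p\,g_{y_j}(Lv-\log p)\,\overline{g_{y_j}(Lv'-\log p)} .
\]
Split the range of $\log p$ into intervals of length $\asymp1/L$, and note that $Lv-\log p\geq L/20$. The prime number theorem with its classical error term and \eqref{eq:moments} show that $C_j(v,v')$ differs from
\[
\lambda\int_{j/n}^{(j+1)/n}g_{y_j}(L(v-r))\,\overline{g_{y_j}(L(v'-r))}\,\frac{dr}r
\]
by $O_n(\lambda L^{-1/2})$ in $L^1(\PP)$. Apply Lemma \ref{lem:conseq}(a) and (c) with $y_j$ in place of $y$. In measure with respect to $d\PP\,dv\,dv'$, we obtain
\[
C_j(v,v')\to0,\qquad C_j(v,v)\to Vc_j(v),\qquad c_j(v):=\int_{j/n}^{(j+1)/n}\rho\Big(\frac{v-r}{j/n}\Big)\frac{dr}r .
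\]

The variable $V_y=e^{-\gamma}n\lambda\|g_{y_1}\|^2/L$ is $\F_{y_1}$-measurable and tends to $V$. Put
\[
X_j(v)=\ee\big(\xi\sqrt\lambda\,T_j(Lv)\big),\qquad Y_j(v)=\exp\big(-|\xi|^2V_y\,c_j(v)/4\big).
\]
We compute $\EE_{y_j}X_j(v)$ and $\EE_{y_j}X_j(v)\overline{X_j(v')}$ by multiplying \eqref{eq:Phi} over the primes of the block. By \eqref{eq:moments}, the cubic errors have total mean $O_\xi(\lambda^{3/2}Ly_1^{-1/2})=o(1)$. So these conditional expectations are $Y_j(v)+o(1)$ and $Y_j(v)Y_j(v')+o(1)$ in measure. By bounded convergence,
\begin{equation}\label{eq:decor}
\EE\iint_{J^2}\Big|\EE_{y_j}\big[(X_j-Y_j)(v)\,\overline{(X_j-Y_j)(v')}\big]\Big|\,dv\,dv'\longrightarrow0 .
\end{equation}
In the identity
\[
\prod_jX_j-\prod_jY_j=\sum_j(X_j-Y_j)\prod_{i<j}X_i\prod_{i>j}Y_i,
\]
the coefficient of $X_j-Y_j$ is $\F_{y_j}$-measurable and bounded by $1$. So \eqref{eq:decor} shows that the integral of each term against $\psi$ tends to $0$ in $L^2(\PP)$. Finally, by dominated convergence as $n\to\infty$,
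\[
\sum_{j<n}c_j(v)\longrightarrow\int_0^1\rho\Big(\frac vr-1\Big)\frac{dr}r=\int_v^\infty\rho(t-1)\frac{dt}t=\rho(v).
\]
This proves \eqref{eq:charf}.
\end{proof}

\subsection{Some local limit theorems}

We shall use Huxley's theorem \cite{Hu} in the form
\begin{equation}\label{eq:huxley}
\pi(x+h)-\pi(x)\sim\frac h{\log x}\qquad\text{uniformly for }x^{0.59}\leq h\leq x .
\end{equation}
Let $\X$ be the set of integers in $(y^{1.05},y^{1.1}]$. For $y^{1.05}\leq x\leq y^{1.1}$ we have
\[
\M(x)=\M_y(x)+\sum_{p>y}f(p)\M(x/p).
\]
The vector $\va(x)=(\M(x/p))_{p>y}$ is $\F_y$-measurable, and its entries have modulus at most $y^{0.1}$. Its Euclidean length satisfies $|\va(x)|^2\gg x/L$, because of the primes in $(x/2,x]$. Define
\[
r(x,x')=\frac{\langle\va(x),\va(x')\rangle}{|\va(x)|\,|\va(x')|},\qquad
\delta(x,x')=\min_{c\in\CC}|\va(x')-c\,\va(x)|^2=(1-|r(x,x')|^2)\,|\va(x')|^2 .
\]
The Gram determinant of $\va(x)$ and $\va(x')$ is $D(x,x')=|\va(x)|^2\delta(x,x')$.

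There is a congruence obstruction to a visit. We have $\ZZ[\omega]/(1-\omega)\cong\ZZ/q\ZZ$, with $q=3,2,1$ for $k=3,4,6$ respectively, and $\M(x)\equiv Q(x)\pmod{1-\omega}$, where $Q(x)$ counts the squarefree integers up to $x$. We call $x\in\X$ \emph{admissible} if it is squarefree and $Q(x)\equiv z\pmod{1-\omega}$. Exactly one of any $q$ consecutive squarefree integers in $\X$ is admissible.

\begin{lemma}\label{lem:llt}
The following hold uniformly in $(f(p))_{p\leq y}$ and in admissible $x,x'$.

{\rm(a)} We have
\[
\PP_y(\M(x)=z)=\frac{q\Delta}{\pi|\va(x)|^2}\Big(\exp\Big(-\frac{|\M_y(x)-z|^2}{|\va(x)|^2}\Big)+o(1)\Big).
\]
The upper bound $O(|\va(x)|^{-2})$ remains true if we also condition on the values of $f$ at any given set of at most $y^{0.7}$ further primes.

{\rm(b)} If $x'-x\geq y^{0.7}$, then
\[
\PP_y(\M(x)=\M(x')=z)=(q\Delta)^2\,\Gamma(x,x')+o\Big(\frac1{D(x,x')}\Big)\ll\frac1{D(x,x')},
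\]
where, with $d\xi$ and $d\xi'$ denoting area measure,
\[
\Gamma(x,x')=\frac1{(2\pi)^4}\iint_{\CC^2}\ee\big(\xi(\M_y(x)-z)+\xi'(\M_y(x')-z)\big)\,e^{-|\xi\va(x)+\xi'\va(x')|^2/4}\,d\xi\,d\xi' .
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the lattice of those $\xi$ with $\ee(\xi\zeta)=1$ for all $\zeta\in(1-\omega)\ZZ[\omega]$. Its Voronoi cell $\mathcal D$ at $0$ has area $(2\pi)^2/(q\Delta)$. The differences of the powers of $\omega$ generate the group $(1-\omega)\ZZ[\omega]$. So $|\Phi|$ is $\Lambda$-periodic and equals $1$ only on $\Lambda$, and with \eqref{eq:Phi} this gives
\begin{equation}\label{eq:Phibound}
|\Phi(\xi)|\leq\exp\big(-c\operatorname{dist}(\xi,\Lambda)^2\big)
\end{equation}
for some $c>0$. By Fourier inversion, the probability in (b) is
\[
\frac{(q\Delta)^2}{(2\pi)^4}\iint_{\mathcal D^2}\ee\big(\xi(\M_y(x)-z)+\xi'(\M_y(x')-z)\big)\prod_{p>y}\Phi\big(\xi\M(x/p)+\xi'\M(x'/p)\big)\,d\xi\,d\xi' .
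\]
By \eqref{eq:huxley}, at least $y^{0.6}$ primes lie in $(\max(x,x'/2),x']$, and each gives a factor $\Phi(\xi')$. So the product is $O(\exp(-cy^{0.1}))$ unless $|\xi'|\leq y^{-0.25}$. In that case each prime in $(x/2,x]$ gives a factor $\Phi(\xi+\epsilon_p)$ with $|\epsilon_p|\leq y^{-0.15}$, and the same bound holds unless $|\xi|\leq2y^{-0.15}$. Since $D(x,x')\leq y^3$, we may restrict the integral to the box defined by these two conditions.

Write $H=|\xi\va(x)+\xi'\va(x')|^2$. In the box every argument of $\Phi$ is $O(y^{-0.05})$, so the product is
\[
\exp\big(-(1/4+O(y^{-0.05}))H\big)=e^{-H/4}+O(y^{-0.05}e^{-H/8}).
\]
On the rest of $\CC^2$, the two sets of primes just used give $H\geq y^{0.1}$, so $e^{-H/4}=o(e^{-H/8})$ there. As $\iint_{\CC^2}e^{-H/8}\,d\xi\,d\xi'=(8\pi)^2/D(x,x')$, part (b) follows.

Part (a) is the same argument with the variable $\xi'$ omitted. Removing $y^{0.7}$ primes leaves $\gg x/L$ primes in $(x/2,x]$ and lowers $|\va(x)|^2$ by at most $y^{0.9}=o(x/L)$, so it does not affect the upper bound.
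\end{proof}

\begin{lemma}\label{lem:var}
Uniformly in $f$, in $\xi,\xi'\in\CC$, and in real $x=e^u$, $x'=e^{u'}$ in $[y^{1.05},y^{1.1}]$,
\begin{multline}\label{eq:form}
\Big|\xi\frac{\va(x)}{\sqrt x}+\xi'\frac{\va(x')}{\sqrt{x'}}\Big|^2=(1+o(1))\int_L^{1.1L}|\xi g(u-t)+\xi'g(u'-t)|^2\frac{dt}t\\+O\big(y^{-0.2}(|\xi|^2+|\xi'|^2)\big).
\end{multline}
Consequently,
\begin{equation}\label{eq:varlimits}
\sup_{v\in J}\Big|\frac{\lambda|\va(y^v)|^2}{y^v}-V\log v\Big|\longrightarrow0,\qquad
\frac1{L^2}\sum_{x,x'\in\X}\frac{\EE|r(x,x')|}{xx'}\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
On $(y,y^{1.1}]$, the function $w\mapsto|\xi\M(x/w)/\sqrt x+\xi'\M(x'/w)/\sqrt{x'}|^2$ is $O((|\xi|^2+|\xi'|^2)y^{0.1}/w)$. This range splits into $O(y^{0.1})$ intervals $(A,B]$ with $B\leq2A$ on which the function is constant. By \eqref{eq:huxley}, such an interval contains $(1+o(1))\int_A^Bdw/\log w+O(A^{0.59})$ primes. Summing over the intervals and substituting $w=e^t$ gives \eqref{eq:form}.

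In particular
\begin{equation}\label{eq:diag}
\frac{|\va(y^v)|^2}{y^v}=(1+o(1))\int_0^{v-1}\frac{|g(Lt)|^2}{v-t}\,dt ,
\end{equation}
the integral being $\gg1/L$. By Lemma \ref{lem:conseq}(a) and monotonicity, $\lambda I(Lt)/L\to Vt$ uniformly for $0\leq t\leq1$. Integration by parts gives the first limit in \eqref{eq:varlimits}.

Polarizing \eqref{eq:form}, and using this limit and Lemma \ref{lem:conseq}(c) with $(r_1,r_2)=(1,1.1)$, we get $\iint_{J^2}|r(y^v,y^{v'})|\,dv\,dv'\to0$. The second limit follows, because $|r|\leq1$ and $r(x,x')$ depends only on the integer parts of $x$ and $x'$.
\end{proof}

For large $y$ and all $x\in\X$, formula \eqref{eq:diag} also shows that
\begin{equation}\label{eq:varsize}
|\va(x)|^2\gg\frac{x\,I(L/20)}{L}\quad\text{always},\qquad |\va(x)|^2\asymp_\kappa\frac x\lambda\quad\text{on }\G .
\end{equation}

\subsection{Some results for pairs of visits}

We treat short, medium and long gaps in turn. For $K\geq1$, let $\mathcal S_K$ be the set of positive integers $x$ such that
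\[
Q(x+h)-Q(x)\geq0.605\,h-K\qquad\text{for all integers }1\leq h\leq x .
\]

\begin{lemma}\label{lem:short}
The upper density of the complement of $\mathcal S_K$ tends to $0$ as $K\to\infty$. For large $y$ and $x\in\mathcal S_K\cap\X$,
\[
\sum_{1\leq h<y^{0.7}}\PP\big(\M(x+h)=\M(x)\big)\ll_K L .
\]
\end{lemma}

\begin{proof}
Fix an integer $w\geq 2$. The integers not divisible by $p^2$ for any $p\leq w$ form a periodic set of density greater than $6/\pi^2>0.607$. The set $\mathcal B$ of integers divisible by some $p^2$ with $p>w$ has at most $T/w$ elements up to $T$. If $K$ exceeds the period and $x\notin\mathcal S_K$, then $|\mathcal B\cap(x,x+h]|>0.002h$ for some $h\leq x$. By the Hardy--Littlewood maximal inequality, this happens for $O(T/w)$ integers $x\leq T$. This proves the first claim.

Let $t(h)$ be the number of squarefree $n\in(x,x+h]$ with $P(n)>h$. For such $n$, the prime $P(n)$ divides no other integer of the interval. If we condition on $f$ at all primes other than these, then $\M(x+h)-\M(x)$ is a constant plus a sum of $t(h)$ independent uniform $k$th roots of unity. By \eqref{eq:Phibound} and Fourier inversion, it vanishes with probability $O(1/(1+t(h)))$. So it is enough to show that $t(h)\geq ch-K$ with an absolute $c>0$.

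Suppose that $h\leq x^{0.6}$. The number of squarefree $n\in(x,x+h]$ with $P(n)\leq h$ is at most
\[
\frac1{\log x}\sum_{p\leq h}\Big(\frac hp+1\Big)\log p=\frac{h\log h+O(h)}{\log x}\leq0.601\,h,
\]
and so $t(h)\geq0.004h-K$. If $x^{0.6}<h<y^{0.7}$, count the $n=pm$ with $m\leq x^{0.01}$ squarefree. By \eqref{eq:huxley}, $t(h)\gg\sum_{m\leq x^{0.01}}\mu^2(m)h/(m\log x)\gg h$.
\end{proof}

The second half of the next proof is a fourth moment computation of the kind used for short intervals in \cite{CS,SX}.

\begin{lemma}\label{lem:medium}
For large $y$ and $x\in\X$,
\[
\sum_{\substack{x'\in\X\\ x+y^{0.7}\leq x'\leq3x/2}}\EE\,\frac1{\delta(x,x')}\ll L\log\log L .
\]
\end{lemma}

\begin{proof}
Put $h=x'-x$, $T=x/h\in[2,y^{0.4}]$, $\va=\va(x)$ and $\vb=\va(x')-\va(x)$, so that $\delta=\delta(x,x')=\min_c|\vb-c\va|^2$. By \eqref{eq:huxley}, for each $m\leq y^{0.008}$ the interval $(x/m,x'/m]$ contains $\gg h/(mL)$ primes, all larger than $y$.

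We first show that, for every $f$,
\begin{equation}\label{eq:det}
\delta\gg\frac{h\log T}{L}.
\end{equation}
The primes in $(3x/4,x]$ have $\va_p=1$ and $\vb_p=0$. If $|c|\geq\frac12T^{-1/50}$, they contribute $\gg hT^{24/25}/L$ to $|\vb-c\va|^2$, which suffices. Otherwise let $m\leq T^{1/50}$ be squarefree and let $p\in(x/m,x'/m]$. The interval $(x/p,x'/p]$ contains $m$ and has length less than $m/T<1$. So $p$ determines $m$, and $|\vb_p|=1$ while $|\va_p|<m$. Thus $|\vb_p-c\va_p|\geq1/2$, and summing over $p$ and $m$ gives \eqref{eq:det}.

For large $T$ we can usually do better. We have $\delta=|\vb|^2-|\langle\vb,\va\rangle|^2/|\va|^2$. Expand $|\vb|^2$ as a combination of the products $f(m)\overline{f(m')}$, and let $B_0$ and $B_1$ be the parts with $m=m'$ and $m\neq m'$. Then $B_0$ is deterministic, and
\[
B_0\gg\sum_{m\leq y^{0.008}}\mu^2(m)\frac{h}{mL}\gg h .
\]
In both $B_1$ and $\langle\vb,\va\rangle$ we have $m,m'\leq y^{0.1}$. The coefficient of $f(m)\overline{f(m')}$ counts certain primes $p$ with $x<p\max(m,m')\leq x'$, so it is at most $2h/\max(m,m')$. Collect the terms for which $m/m'$ equals a given reduced fraction $\ell/\ell'$. The coefficient of $f(\ell)\overline{f(\ell')}$ is then $O(hL/\max(\ell,\ell'))$, and in $B_1$ it vanishes unless $0<|\ell-\ell'|\leq\max(\ell,\ell')/T$. By orthonormality,
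\[
\EE|B_1|^2\ll\frac{h^2L^3}{T},\qquad \EE\frac{|\langle\vb,\va\rangle|^2}{|\va|^2}\ll\frac Lx\,h^2L^3=\frac{hL^4}{T}.
\]
Hence $\delta\geq B_0/2$ outside an event of probability $O(L^4/T)$. Using \eqref{eq:det} on that event, we get $\EE(1/\delta)\ll1/h$ for $T\geq L^5$. The sum in the lemma is therefore
\[
\ll\sum_{h\leq x/L^5}\frac1h+\sum_{x/L^5<h\leq x/2}\frac{L}{h\log(x/h)}\ll L\log\log L .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:long}
Fix $\kappa$ and $0<\eta<1/40$, and let $y$ be large. On $\G$, for every $x\in\X$,
\[
\sum_{\substack{x'\in\X\\ 3x/2<x'\leq xy^\eta}}\frac1{\delta(x,x')}\ll_\kappa\eta^{1/4}\lambda L,
\]
and $1-|r(x,x')|^2\gg_{\kappa,\eta}1$ for all $x'\in\X$ with $x'>xy^\eta$.
\end{lemma}

\begin{proof}
Implied constants may depend on $\kappa$. For $1/3\leq\tau\leq L/20$ put
\[
d(\tau)=\sqrt{\lambda/L}\ \min_{c\in\CC}\|g-cS_\tau g\|_{L/20}.
\]
Since $S_\tau g$ vanishes on $(0,\tau)$, the definition \eqref{eq:good} gives
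\begin{equation}\label{eq:dlow}
d(\tau)^2\geq\kappa(\tau/L)^{3/2}.
\end{equation}
Let $x'>3x/2$ and $\tau=\log(x'/x)$. By \eqref{eq:varsize}, the minimum defining $\delta(x,x')$ is attained at some $c\ll\sqrt{x'/x}$. Apply \eqref{eq:form} with $\xi'=1$ and $\xi=-c\sqrt{x/x'}$, and keep only the range $u'-L/20\leq t\leq u'$. The error term is negligible by \eqref{eq:dlow}, and we obtain
\begin{equation}\label{eq:deltad}
\delta(x,x')\gg\frac{x'}{\lambda}\,d(\tau)^2 .
\end{equation}
With \eqref{eq:dlow} and \eqref{eq:varsize}, this proves the second claim.

For the first claim we show that $d$ cannot be small at two nearby points. The operator $S_\epsilon$ is a contraction of $L^2(0,L/40)$, and
\[
\xi^n-\xi'^{\,n}S_{n\epsilon}=\Big(\sum_{j=0}^{n-1}\xi^j(\xi'S_\epsilon)^{n-1-j}\Big)(\xi-\xi'S_\epsilon).
\]
Hence $\Theta(n\epsilon)\leq n\Theta(\epsilon)$. For $0<\epsilon\leq1$, choose $n$ with $n\epsilon\in[1,2]$. Then \eqref{eq:good} gives $\Theta(\epsilon)\gg\epsilon\sqrt{L/\lambda}$.

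Now let $1/3\leq\tau_1<\tau_2\leq L/40$ with $\tau_2-\tau_1\leq1$, and let $c_1,c_2$ attain the minima in $d(\tau_1),d(\tau_2)$. We claim that
\begin{equation}\label{eq:repel}
d(\tau_1)+d(\tau_2)\gg\tau_2-\tau_1 .
\end{equation}
If $|c_1|<1/2$, then $d(\tau_1)^2\geq\lambda I(L/20)/(4L)\gg1$. If $|c_1|\geq1/2$, then by the triangle inequality
\[
\sqrt{L/\lambda}\,\big(d(\tau_1)+d(\tau_2)\big)\geq\|c_1g-c_2S_{\tau_2-\tau_1}g\|_{L/20-\tau_1}\geq\tfrac12\Theta(\tau_2-\tau_1).
\]
In both cases \eqref{eq:repel} follows.

For $1\leq j\leq3\eta L$, let $U_j$ be the part of $[j/3,(j+1)/3]$ not exceeding $\eta L$. Choose $\tau_j^*\in U_j$ with $d(\tau_j^*)\leq2\inf_{U_j}d$. By \eqref{eq:dlow} and \eqref{eq:repel},
\[
d(\tau)^2\gg\epsilon_j^2+(\tau-\tau_j^*)^2\quad(\tau\in U_j),\qquad \epsilon_j=(j/L)^{3/4}.
\]
The $x'$ for which $\log(x'/x)$ lies in a subinterval of $U_j$ of length at most $\epsilon_j$ have $\sum1/x'\ll\epsilon_j$. So by \eqref{eq:deltad}, those with $\log(x'/x)\in U_j$ contribute $O(\lambda/\epsilon_j)$ to the sum in the lemma. Finally, $\sum_{j\leq3\eta L}(L/j)^{3/4}\ll\eta^{1/4}L$.
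\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
The assertion about $V$ is contained in Lemmas \ref{lem:chaos} and \ref{lem:conseq}(a). Let
\[
Z=Z(y)=N_z(y^{1.1})-N_z(y^{1.05}),
\]
which is the number of admissible $x$ with $\M(x)=z$. We first prove that
\begin{equation}\label{eq:block}
\frac{Z}{\lambda L}\longrightarrow\frac1{20}\cdot\frac{6\Delta}{\pi^3V}.
\end{equation}

\emph{The conditional mean.} By Lemma \ref{lem:llt}(a) and \eqref{eq:varlimits}, uniformly for admissible $x=y^v$,
\[
\PP_y(\M(x)=z)=\frac{q\Delta\lambda}{\pi Vx\log v}\Big(\exp\Big(-\frac{\lambda|g_y(Lv)|^2}{V\log v}\Big)+o(1)\Big).
\]
When $x$ moves through an interval of length $\sqrt x/L$, the quantity $\sqrt\lambda\,g_y(\log x)$ changes by $o(1)$. Such an interval contains $(6/(\pi^2q)+o(1))\sqrt x/L$ admissible integers, by the classical estimate $Q(x)=6x/\pi^2+O(\sqrt x/\log^2x)$ (see \cite{Wa}). Therefore
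\[
\frac{\EE_yZ}{\lambda L}=\frac{6\Delta}{\pi^3V}\int_J\exp\Big(-\frac{\lambda|g_y(Lv)|^2}{V\log v}\Big)\frac{dv}{\log v}+o(1).
\]
By Lemma \ref{lem:equi}, the integral tends to $\int_Jdv/(\log v+\rho(v))$. This equals $1/20$, because $\rho(v)=1-\log v$ on $J$. Thus \eqref{eq:block} holds with $\EE_yZ$ in place of $Z$.

\emph{The conditional variance.} Fix $\kappa$, $K$ and $\eta$, and let $Z^*$ count only the visits at times $x\in\mathcal S_K$. Implied constants may depend on $\kappa$. On $\G$ we have $\PP_y(\M(x)=z)\ll\lambda/x$, by Lemma \ref{lem:llt}(a) and \eqref{eq:varsize}. So Lemma \ref{lem:short} and partial summation give
\begin{equation}\label{eq:discard}
\lim_{K\to\infty}\limsup_{y\to\infty}\frac{\EE[\one_\G(Z-Z^*)]}{\lambda L}=0 .
\end{equation}
Expand $\EE[\one_\G(Z^*-\EE_yZ^*)^2]$ as a sum of conditional covariances over admissible $x\leq x'$ in $\mathcal S_K$. The diagonal contributes $O(\lambda L)$. For $x<x'\leq xy^\eta$ we bound the covariance above by $\PP_y(\M(x)=\M(x')=z)$.

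Suppose that $0<x'-x<y^{0.7}$. At most $y^{0.7}$ primes $p>y$ divide an integer in $(x,x']$. Conditioning on these and on $\F_y$ determines both $\one_\G$ and $\M(x')-\M(x)$. So by Lemma \ref{lem:llt}(a),
\[
\PP\big(\G\cap\{\M(x)=\M(x')=z\}\big)\ll\frac\lambda x\,\PP\big(\M(x')=\M(x)\big).
\]
By Lemma \ref{lem:short}, these pairs contribute $O_K(\lambda L^2)$.

If $x'-x\geq y^{0.7}$, then on $\G$ Lemma \ref{lem:llt}(b) gives
\[
\PP_y(\M(x)=\M(x')=z)\ll\frac{\lambda}{x\,\delta(x,x')}.
\]
By Lemma \ref{lem:medium}, the pairs of this kind with $x'\leq3x/2$ contribute $O(\lambda L^2\log\log L)$. By Lemma \ref{lem:long}, those with $3x/2<x'\leq xy^\eta$ contribute $O(\eta^{1/4}\lambda^2L^2)$.

There remain the pairs with $x'>xy^\eta$. In $\Gamma(x,x')$, rescale $\xi$ and $\xi'$ by $|\va(x)|$ and $|\va(x')|$. The quadratic form becomes $|\xi|^2+|\xi'|^2+2\Re(r\xi\overline{\xi'})$, where $r=r(x,x')$, and on $\G$ we have $1-|r|\gg_\eta1$ by Lemma \ref{lem:long}. Replacing $r$ by $0$ therefore changes $\Gamma(x,x')$ by $O_\eta(|r|\lambda^2/(xx'))$. It also turns $(q\Delta)^2\Gamma(x,x')$ into the product of the main terms of Lemma \ref{lem:llt}(a) at $x$ and $x'$. So on $\G$ the conditional covariance is
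\[
\ll_\eta\frac{\lambda^2}{xx'}\big(|r(x,x')|+o(1)\big),
\]
and by \eqref{eq:varlimits} these pairs contribute $o(\lambda^2L^2)$.

Since $\log\log L=2\log\lambda=o(\lambda)$ and $\eta$ is arbitrary, we conclude that
\[
\EE\big[\one_\G(Z^*-\EE_yZ^*)^2\big]=o(\lambda^2L^2).
\]
Letting $K\to\infty$ in \eqref{eq:discard}, and then $\kappa\to0$ in \eqref{eq:goodprob}, we get $(Z-\EE_yZ)/(\lambda L)\to0$. This proves \eqref{eq:block}.

\emph{Summing over scales.} Now let $L=\log X$ and $\lambda=\sqrt{\log L}$. Put $\theta=21/22$, $L_j=\theta^jL/1.1$ and $y_j=e^{L_j}$ for $j\geq0$. Then $Z(y_j)$ counts the visits during $(X^{\theta^{j+1}},X^{\theta^j}]$, and $L_j/20=(\theta^j-\theta^{j+1})L$. By \eqref{eq:block}, for each fixed $n$,
\begin{equation}\label{eq:top}
\frac{N_z(X)-N_z(X^{\theta^n})}{\lambda L}\longrightarrow(1-\theta^n)\frac{6\Delta}{\pi^3V}.
\end{equation}
The $j$ for which $y_j$ is below a large constant contribute $O(1)$ visits in all. For the other $j$, Lemma \ref{lem:llt}(a) and \eqref{eq:varsize} give $\EE_{y_j}Z(y_j)\ll L_j^2/I(L_j/20)$. The event
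\[
I(L_j/20)\geq\kappa\Big(\frac{L_j}{20L}\Big)^{3/2}\frac L\lambda
\]
belongs to $\F_{y_j}$ and contains $\G(X,\kappa)$. Hence
\[
\EE\big[\one_{\G(X,\kappa)}N_z(X^{\theta^n})\big]\ll_\kappa1+\lambda L\sum_{j\geq n}\theta^{j/2}\ll1+\theta^{n/2}\lambda L .
\]
Combine this with \eqref{eq:top} and \eqref{eq:goodprob}, and let $n\to\infty$ and then $\kappa\to0$. The theorem follows.
\end{proof}

\section{The multiplicative random walk in other dimensions}\label{sec:polya}

For general $k$, the ring $\ZZ[\omega]$ is a free abelian group of rank $d=\varphi(k)$, so $\M$ may be regarded as a multiplicative random walk on $\ZZ^d$. P\'olya's dichotomy holds for it.

\begin{corollary}
If $k\in\{2,3,4,6\}$, that is, if $d\leq2$, then almost surely $\M$ visits every element of $\ZZ[\omega]$ infinitely often. For every other $k\geq2$, almost surely $\M$ visits each element only finitely often.
\end{corollary}

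\begin{proof}
The case $k=2$ is \cite[Corollary 1.1]{AHZ}, and the cases $k=3,4,6$ follow from Theorem \ref{thm:main}. Otherwise $d\geq4$. Given $\F_{x/2}$, the sum $\M(x)$ is a constant plus $n\gg x/\log x$ independent uniform $k$th roots of unity. Their differences generate $(1-\omega)\ZZ[\omega]$, which has rank $d$. By the standard bound for a genuinely $d$-dimensional random walk \cite[Section 7]{Sp}, we get $\PP(\M(x)=z)\ll_k n^{-d/2}\ll(\log x)^2/x^2$. The Borel--Cantelli lemma completes the proof.
\end{proof}

The convergence in Theorem \ref{thm:main} is in probability, so it holds almost surely along a suitable sequence of $X$. Our method does not control all large $X$ simultaneously, which leaves the following problem.

\medskip
\noindent\textit{Question.} For $k\in\{3,4,6\}$, what are the almost sure upper and lower limits of $N_z(X)/(\log X\sqrt{\log\log X})$?

\end{document}
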